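\documentclass[12pt,a4paper]{amsart}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thma}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\image}{Im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\newcommand{\hHom}{\widehat{\Hom}}
\newcommand{\hEnd}{\widehat{\End}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\hT}{\widehat{\mathcal{T}}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
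\newcommand{\Se}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title[Representation type of blocks]{Representation type of blocks with finitely generated cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the representation type of a block of a finite dimensional Hopf algebra with finitely generated cohomology can be read off from any single non-periodic component of its stable Auslander-Reiten quiver: the block is wild if and only if this component is $\Z[\bA_\infty]$. The same holds for connected selfinjective algebras that satisfy (Fg) and whose Nakayama functor has finite order. In particular, Erdmann's theorem on wild blocks of finite groups holds for all finite group schemes.
\end{abstract}

\maketitle

\section*{Introduction}

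By Drozd's theorem \cite{D80}, a finite dimensional algebra is representation-finite, tame or wild. For a block of a finite group the defect group decides which case occurs. Blocks of Hopf algebras have no defect groups, and the main general tool is the complexity: if cohomology is finitely generated, a module of complexity at least three forces wildness. This is due to Farnsteiner \cite{Fa07} for finite group schemes, and to Bergh and Solberg \cite{BS10} and Feldvoss and Witherspoon \cite{FW10}, \cite{FW11} in general. In complexity two both tame and wild blocks occur. For this reason K\"ulshammer \cite{K11} had to compute quivers and relations to settle the last cases of his work on Frobenius-Lusztig kernels.\\

For group algebras the Auslander-Reiten quiver is a finer invariant. Erdmann \cite{Er95} proved that all stable components of a wild block have tree class $\bA_\infty$. Her proof uses the structure of finite $p$-groups, and analogues have been pursued one class of algebras at a time. They are known, for instance, for quantum complete intersections \cite{BE11}, for components of complexity at least three of finite group schemes \cite{Fa07b}, and for those components of small quantum groups that contain a module for the Lusztig form \cite{K12}. In general one has the theorem of Kerner and Zacharia \cite{KZ11}, which leaves open the Euclidean diagrams, $\bA_\infty^\infty$ and $\bD_\infty$. In this paper we prove Erdmann's theorem, together with its converse, from finite generation of cohomology:

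\begin{thma}
Let $A$ be a block of an (fg)-Hopf algebra, or a connected (Fg)-selfinjective algebra whose Nakayama functor has finite order. Let $\Theta$ be any non-periodic component of the stable Auslander-Reiten quiver of $A$. Then $A$ is wild if and only if $\Theta\cong\Z[\bA_\infty]$. In particular, if $A$ is wild, then every stable component is a tube or isomorphic to $\Z[\bA_\infty]$.
\end{thma}

The conditions (fg) and (Fg) are recalled in Section 3. The theorem applies to all blocks of all finite group schemes in every characteristic, and to all symmetric algebras satisfying (Fg).\\

To exclude $\bA_\infty^\infty$ and $\bD_\infty$ we have to prove that an algebra is tame without knowing its quiver or relations. This rests on a result about arbitrary connected selfinjective algebras (Theorem \ref{global}): if such an algebra is wild, then the indecomposable modules that lie in infinite families generate its stable category. We then show that a component $\Z[\bA_\infty^\infty]$ or $\Z[\bD_\infty]$ confines all such families to a proper thick subcategory. For the converse we attach a noncommutative curve to a module over a tame block and apply Drozd's description of tame orders \cite{D90}.\\

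Section 1 contains the result on families, and Section 2 applies it to Euclidean components. In Section 3 we collect facts on localizations of the stable category. Sections 4 and 5 deal with $\Z[\bA_\infty^\infty]$ and $\Z[\bD_\infty]$. In the last section we treat $\Z[\bA_\infty]$ and deduce the Main Theorem.\\

The field $k$ is algebraically closed of arbitrary characteristic, and $A$ is a finite dimensional $k$-algebra. Modules over $A$ are finite dimensional unless stated otherwise. For Auslander-Reiten theory we refer to \cite{ARS95}.

\section{Parameters of extensions by simple modules}

In this section we study how the number of parameters of a module changes when a simple module is added or removed. The method is modelled on Lusztig's symplectic treatment of quiver representations \cite{L91}. Kodaira-Spencer classes and their naturality have also been used in \cite{CCWX26}, to prove the converse of Crawley-Boevey's theorem on homogeneous tubes.\\

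Fix an algebraically closed extension $\F$ of $k$ of infinite transcendence degree. For an $A\otimes\F$-module $X$ let $\ell(X)$ be its length, and let $p(X)$ be the least transcendence degree over $k$ of a subfield over which $X$ is defined. For a module over a finitely generated extension $L$ of $k$ we define $p$ by means of any $k$-embedding $L\to\F$. We have $p(X\oplus Y)\leq p(X)+p(Y)$. Passing to a cosyzygy, or to the quotient by an isotypic component of the socle, does not increase $p$.

Regard $X$ as an $\F$-point of the variety of $d$-dimensional modules. Let $V$ be the smallest closed $\GL_d$-stable $k$-subvariety containing it, and let $F=k(V)^{\GL_d}$. By Rosenlicht's theorem \cite{Ro56}, the orbit of $X$ is the generic fibre of a rational quotient of $V$ with function field $F$. Hence $F$ embeds into every field of definition of $X$, and $X$ is defined over the algebraic closure of $F$. So $p(X)$ is the transcendence degree of $F$.

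If $A$ is not wild, the modules of dimension $d$ lie in finitely many families with at most $d$ parameters, so that $p(X)\leq\dim X$ for all $X$. If $A$ is wild, we apply a representation embedding to a generic pair of $n\times n$-matrices and obtain modules $X_n$ with
\begin{equation}\label{quadratic}
\dim X_n=O(n)\quad\text{and}\quad p(X_n)\geq n^2.
\end{equation}

Let $X$ be given by $\rho:A\to M_d(L)$. The entrywise differential $d\rho$ is a derivation of $A$. It defines the Kodaira-Spencer class $\kappa_X\in\Ext^1(X,X)\otimes_L\Omega^1_{L/k}$, which is compatible with field extensions. Differentiating $f\rho_X=\rho_Yf$ shows that $f\kappa_X=\kappa_Yf$ for every homomorphism $f:X\to Y$. A linear form $\theta$ on $\Ext^1(X,X)$ gives a $1$-form $\theta(\kappa_X)$, and hence a $2$-form $d(\theta(\kappa_X))$.

\begin{lem}\label{rank}
\begin{enumerate}[(i)]
\item If $L=k(V)$ and $X$ is the generic point of $V$, then $\kappa_X=\sum_{i=1}^{p(X)}\xi_i\otimes dy_i$ with linearly independent $\xi_i$ and linearly independent $dy_i$.
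\item For arbitrary $L$, $X$ and $\theta$, the rank of $d(\theta(\kappa_X))$ is at most $2p(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let the $y_i$ form a separating transcendence basis of $F$. Since $F$ is a fixed field, $k(V)$ is separable over it. Thus the $dy_i$ are independent, and the derivations of $k(V)$ that kill them are the tangent vectors to the orbit. Stabilizers of modules are smooth, so these are exactly the derivations on which $\kappa_X$ vanishes. This proves (i).

For (ii), extend scalars to the function field of $\GL_d$ over $L$. This does not change the rank, and $X$ becomes isomorphic to a base change of the generic point of $V$. By (i) we get $\theta(\kappa_X)=\sum_{i=1}^{p(X)}a_i\,dy_i$.
\end{proof}

\begin{lem}\label{hecke}
Let $S$ be simple and $\Hom(S,X)\neq0$. Then there is a non-split sequence $0\to S\to Y\to X\to0$ with $p(Y)\geq p(X)$, or there is an embedding $S\to X$ with $p(X/S)\geq p(X)-1$.
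\end{lem}

\begin{proof}
We may take $X$ as in Lemma \ref{rank} (i). Let $T$ be the dual of $\Ext^1(X,X)$, viewed as an affine space over $k(V)$. The $t_i=\theta(\xi_i)$ are independent linear functions on $T$. So at the generic point of $T$ the form $d(\theta(\kappa_X))=\sum dt_i\wedge dy_i$ has rank $2p(X)$. At the generic point of a hypersurface its rank is at least $2p(X)-2$, because only one relation is imposed on the differentials. Consider the bilinear form $(u,\eta)\mapsto\theta(u\eta)$ on $\Hom(S,X)\times\Ext^1(X,S)$.

Suppose that $\dim\Ext^1(X,S)>\dim\Hom(S,X)$. Take $\theta$ generic and choose $\eta\neq0$ with $\theta(u\eta)=0$ for all $u$. Let $\pi:Y\to X$ be the extension given by $\eta$. The classes $u\eta$ form the kernel of $\pi^*:\Ext^1(X,X)\to\Ext^1(Y,X)$, so $\theta=\theta'\pi^*$ for some linear form $\theta'$. Then
\[(\theta'\pi_*)(\kappa_Y)=\theta'(\kappa_X\pi)=\theta(\kappa_X),\]
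and Lemma \ref{rank} (ii) yields $p(Y)\geq p(X)$.

Otherwise there is $u\neq0$ with $\theta(u\eta)=0$ for all $\eta$, where $\theta$ is the generic point either of $T$ or of a component of the hypersurface on which the determinant of the bilinear form vanishes. Let $\pi:X\to X/S$ be the cokernel of $u$. Now $\theta$ vanishes on the kernel of $\pi_*:\Ext^1(X,X)\to\Ext^1(X,X/S)$. Writing $\theta=\theta'\pi_*$ we get $(\theta'\pi^*)(\kappa_{X/S})=\theta(\kappa_X)$, and hence $p(X/S)\geq p(X)-1$.
\end{proof}

Let $\Sigma$ be the set of simple modules $S$ such that $p(X)/\ell(X)$ is unbounded on the indecomposable modules $X$ with $\Hom(S,X)\neq0$.

\begin{prop}\label{key}
Let $S\in\Sigma$ and let $c\geq1$ be an integer. Then there is an exact sequence $0\to S\to Y\to Y'\to0$ in which $Y$ and $Y'$ are indecomposable and both satisfy $p\geq c\ell/3$.
\end{prop}

\begin{proof}
Among the indecomposable modules $X$ with $\Hom(S,X)\neq0$, $\ell(X)\geq2$ and $p(X)>c(2\ell(X)-3)$ choose one of minimal length $\ell$. Since $3(2\ell-3)\geq\ell+1$, it suffices to show that the module provided by Lemma \ref{hecke} is indecomposable. Assume that it is a direct sum of indecomposables $Y_1,\dots,Y_r$ with $r\geq2$.

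In the first case of the lemma no $Y_i$ is isomorphic to $S$ and every component $S\to Y_i$ is non-zero, because $X$ is indecomposable and the sequence does not split. Hence $2\leq\ell(Y_i)<\ell$. Minimality gives $p(Y)\leq c(2(\ell+1)-3r)\leq c(2\ell-4)$, a contradiction.

In the second case we claim that $p(Y_i)\leq c(2\ell(Y_i)-1)$. If $\Hom(S,Y_i)\neq0$, this is clear from minimality. Otherwise let $X_i$ be the preimage of $Y_i$ in $X$. It is a non-split extension of $Y_i$ by $S$, and $S$ is an isotypic component of its socle. So $X_i$ is indecomposable and $p(Y_i)\leq p(X_i)$, and the claim follows by minimality. Summing up gives $p(X/S)\leq c(2\ell-4)<p(X)-1$, again a contradiction.
\end{proof}

We now return to modules over $k$.

\begin{thm}\label{global}
Let $A$ be a connected wild selfinjective algebra and let $S$ be a simple $A$-module. Then there are exact sequences $0\to S\to Y_n\to Y_n'\to0$, $n\in\mathbb{N}$, such that the $Y_n$ are pairwise non-isomorphic indecomposable modules of the same dimension, and so are the $Y_n'$.
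\end{thm}

\begin{proof}
By \eqref{quadratic} and the subadditivity of $p$, the set $\Sigma$ is not empty. Let $S_1\in\Sigma$ and $\Ext^1(S_2,S_1)\neq0$, and take a sequence for $S_1$ as in Proposition \ref{key}. Then $\Hom(S_2,Y')\neq0$ or $\Ext^1(S_2,Y)\neq0$. Thus $S_2$ embeds into $Y'$ or into $\Omega^{-1}Y$. We have $p(\Omega^{-1}Y)=p(Y)$ and $\ell(\Omega^{-1}Y)\leq\dim A\cdot\ell(Y)$. As $c$ is arbitrary, $S_2\in\Sigma$.

It follows that the injective hulls of the modules in $\Sigma$ have all their composition factors in $\Sigma$. They are projective, so by counting they are the projective covers of the modules in $\Sigma$. Since $A$ is connected, $\Sigma$ contains all simple modules.

Finally, a sequence for $S$ as in Proposition \ref{key} spreads out over an irreducible $k$-variety. After shrinking this variety, its fibres are exact sequences with indecomposable terms. Since $p(Y)$ and $p(Y')$ are positive, each isomorphism class of middle or end terms occurs only on a nowhere dense subset. We can therefore choose the required fibres one after another.
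\end{proof}

\section{Euclidean components}

From now on $A$ is connected and selfinjective, $\T$ is its stable category, and $\Hom$ denotes morphisms in $\T$. The shift is $[1]=\Omega^{-1}$ and the Serre functor is $\Se=\tau[1]$. We write $\langle g,y\rangle$ for the perfect pairing between $g\in\Hom(U,\Se L)$ and $y\in\Hom(L,U)$. It depends only on $gy$. The possible shapes of components are limited by the following result.

\begin{thm}[{\cite[Main Theorem]{KZ11}}]\label{webb}
A non-periodic stable component consisting of modules of finite complexity is isomorphic to $\Z[\Delta]$, where $\Delta$ is a Euclidean diagram, $\bA_\infty$, $\bA_\infty^\infty$ or $\bD_\infty$.
\end{thm}

The Euclidean diagrams can be handled without any assumption on cohomology.

\begin{prop}\label{euclid}
If $A$ has a stable component $\Theta\cong\Z[\Delta]$ with $\Delta$ Euclidean, then $A$ is not wild.
\end{prop}

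\begin{proof}
For $U$ indecomposable put $f_U=\dim\Hom(U,-)$. For an almost split triangle $\tau Z\to E\to Z\to\Se Z$, the number $f_U(\tau Z)-f_U(E)+f_U(Z)$ counts the $i\in\{0,1\}$ with $U[i]\cong Z$. Let $x_n$ be the vector of values of $f_U$ on the slice $\tau^n\Delta$. Then $x_{n+1}=\Phi x_n+y_n$, where $\Phi$ is the Coxeter transformation and $y_n$ is a sum of dimension vectors of indecomposable injective $k\Delta$-modules, one for each failure of additivity. The defect is $\Phi$-invariant and positive on these vectors. Moreover, for some $h>0$, the vector $\Phi^hx-x$ is the defect of $x$ times a fixed non-zero multiple of the null root (see \cite{DR76}).

If neither $U$ nor $U[1]$ lies in $\Theta$, then $x_n\geq0$ for all $n\in\Z$ forces the defect to vanish, so $f_U$ is bounded on $\Theta$. If $U\in\Theta$, then the defects of $x_n$ for $n\gg0$ and for $n\ll0$ differ. Hence $\dim\Hom(U,\tau^nU)$ tends to infinity for $n\to\infty$ or for $n\to-\infty$. It follows that the $\tau$-orbit of $U$ contains only finitely many modules of each dimension, and so does $\Theta$.

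Assume that $A$ is wild. For every simple $S$ we can then choose $n$ in Theorem \ref{global} such that $f_{Y_n}$ and $f_{\Omega Y_n'}$ are bounded on $\Theta$. So $f_S$ is bounded. Thus the modules in $\Theta$ have socles of bounded length and hence bounded dimension, a contradiction.
\end{proof}

\section{General facts on localization}

Here we fix the finiteness conditions and introduce the completion of $\T$ at a point of the support variety. For supports and Koszul objects see \cite{BIK08}.

\begin{defn}[cf. \cite{FW10}, \cite{EHTSS04}]
A finite dimensional Hopf algebra satisfies (fg) if its even cohomology ring is finitely generated and every $\Ext^\bullet(U,V)$ is a finitely generated module over it. A selfinjective algebra satisfies (Fg) if every $\Ext^\bullet(U,V)$ is finitely generated over a fixed commutative Noetherian graded subalgebra of its Hochschild cohomology ring.
\end{defn}

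For the rest of the paper let $A$ be as in the Main Theorem. The Nakayama automorphism of a Hopf algebra has finite order \cite{FMS97}. So in both cases, taking powers of a system of parameters, we find $m\geq1$ with $\tau^m\cong[-2m]$ and a polynomial ring $R$ with the following properties. Its linear forms act centrally on $\T$ by morphisms $U\to U[2m]$, and every $R$-module $\bigoplus_{n\geq0}\Hom(U,V[2mn])$ is finitely generated. By the naturality of Serre duality, $\Se$ and $\tau$ are $R$-linear.

Let $\mathcal{H}(U,V)$ be the coherent sheaf on $\Proj R$ associated to this module. The support of $U$ is that of $\mathcal{H}(U,U)$. It is empty only for $U=0$. For a closed point $\fp$ we call $U$ \emph{$\fp$-torsion} if its support is contained in $\{\fp\}$. Then a power of $\fp$ kills $U$, and linear forms outside $\fp$ act invertibly on $U$. In particular $U$ is periodic, and there are no non-zero morphisms between torsion objects at different points. Taking successive cones of powers of generators of $\fp$ turns any object into a $\fp$-torsion object, called a Koszul object.

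Let $\mathcal{O}$ be the completed local ring at $\fp$ and let $\hHom(U,V)$ be the completed stalk of $\mathcal{H}(U,V)$. We denote by $\hT$ the idempotent completion of the category with these morphism spaces. A \emph{triangle} in $\hT$ is a direct summand of the image of a distinguished triangle of $\T$.

\begin{lem}\label{completion}
\begin{enumerate}[(i)]
\item The category $\hT$ is Krull-Schmidt. The functors $\tau$ and $[1]$ induce $\mathcal{O}$-linear autoequivalences of it, and $\tau^m$ and $[2m]$ are isomorphic to the identity.
\item If $U$ or $V$ is $\fp$-torsion, then $\Hom(U,V)=\hHom(U,V)$.
\item For $n\gg0$ the space $\Hom(U,V[2mn])$ generates $\hHom(U,V)$ over $\mathcal{O}$. An element of a finite length submodule of $\hHom(U,V)$ comes, up to a unit, from one of these spaces.
\item Triangles induce long exact sequences in both variables. A triangle is determined up to isomorphism by any one of its maps, and a direct sum decomposition of this map extends to the triangle.
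\item Let $Z\in\T$ be indecomposable and non-periodic. Then the almost split triangle ending in $Z$ splits in $\hT$, and $\hEnd(P)$ is infinite dimensional for every non-zero summand $P$ of $Z$ in $\hT$.
\end{enumerate}
\end{lem}

\begin{proof}
Parts (i)--(iii) are standard properties of finitely generated modules. Localization and completion are exact. This gives the long exact sequences, and it shows that a commutative square still extends to a morphism of triangles. The rest of (iv) follows from the $5$-Lemma and lifting of idempotents.

In (v), a linear form outside $\fp$ gives a non-isomorphism $Z[-2m]\to Z$. It kills the connecting morphism $Z\to\Se Z$ and is invertible in $\hT$, so the triangle splits. If $\hEnd(P)$ is finite dimensional, choose powers of generators of $\fp$ that kill $P$, and let $W$ be the corresponding Koszul object of $Z$. The projection $Z\to P$ extends to $W$. By (ii) a non-nilpotent element of $\End(Z)$ then factors through $W$. So $Z$ is a summand of $W$ and hence periodic, a contradiction.
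\end{proof}

\section{Local structure of components $\Z[\bA_\infty^\infty]$ and $\Z[\bD_\infty]$}

In this and the next section $\Theta$ is a component $\Z[\bA_\infty^\infty]$ or $\Z[\bD_\infty]$. We show that the cone of an irreducible map in $\Theta$ behaves like a simple sheaf on a smooth curve.\\

Choose modules $Z_{-1},Z_0,Z_1,\dots$ along an infinite arm of the tree, avoiding the two leaves of $\bD_\infty$, such that there are irreducible maps $Z_{i+1}\to Z_i$. A $\tau$-invariant additive function $\Theta\to\mathbb{N}_0$ has the same value on all $Z_i$. Starting from any irreducible map $a_{-1}:Z_0\to Z_{-1}$, we choose for $i\geq0$ successively almost split triangles
\[\tau Z_i\xrightarrow{(b_i,\;\tau a_{i-1})}Z_{i+1}\oplus\tau Z_{i-1}\xrightarrow{(a_i,\;c_i)}Z_i\xrightarrow{\delta_i}\Se Z_i\]
and triangles
\[L_i\xrightarrow{v_i}Z_i\xrightarrow{a_{i-1}}Z_{i-1}\xrightarrow{w_{i-1}}K_{i-1}=L_i[1].\]
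By the octahedral axiom we may arrange that $K_i=\tau K_{i-1}=\Se L_i$, that $w_ic_i=\tau w_{i-1}$, and that $\delta_i=\pm\Se(v_i)w_i$. Hence, for $\varphi\in\End(Z_i)$,
\begin{equation}\label{character}
\langle w_i,\varphi v_i\rangle\neq0\quad\text{if and only if $\varphi$ is invertible.}
\end{equation}

The first part of the next lemma is the usual factorization property of irreducible maps. The idea of combining it with periodic modules is Erdmann's.

\begin{lem}[cf. {\cite[V.5]{ARS95}}, \cite{Er95}]\label{waist}
Let $L\xrightarrow{v}Z'\xrightarrow{a}Z\xrightarrow{w}K$ be a triangle, where $a$ is one of the maps $a_i$ or $c_i$.
\begin{enumerate}[(i)]
\item For every $g:U\to K$, one of $g$ and $w$ factors through the other. For every $y:L\to U$, one of $y$ and $v$ factors through the other.
\item The support of $K$ is a single point.
\end{enumerate}
\end{lem}

\begin{proof}
Pulling back along $g$ gives a triangle $Z'\to E\to U\to Z'[1]$ and a factorization $Z'\to E\to Z$ of $a$. If $Z'\to E$ splits, then $g$ factors through $w$. If $E\to Z$ splits, then $w$ factors through $g$. The second statement of (i) is dual.

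For a closed point $\fp$ in the support of $K$, let $W_\fp$ be the sum of the translates $\tau^aW[b]$, $0\leq a<m$, $0\leq b<2m$, of a Koszul object $W$ of $K$ at $\fp$. By Nakayama's Lemma $\Hom(W_\fp,K)\neq0$. The function $\dim\Hom(W_\fp,-)$ is additive on $\Theta$ and $\tau$-invariant, so it agrees on $Z'$ and $Z$. Since $W_\fp[1]\cong W_\fp$, the image of $\Hom(W_\fp,w)$ has half the dimension of $\Hom(W_\fp,K)$. Thus $\Hom(W_\fp,w)$ is neither zero nor surjective, and by (i) the map $w$ factors through $W_\fp$. A second point $\mathfrak{q}$ would give a non-zero composite $W_\mathfrak{q}\to Z\to W_\fp\to K$, which is impossible.
\end{proof}

Together with \eqref{character}, part (i) and its dual statement show:
\begin{equation}\label{absorb}
\langle w_i,y\rangle\neq0\;\Rightarrow\; v_i\in\End(Z_i)\,y,\qquad\qquad\langle g,v_i\rangle\neq0\;\Rightarrow\; w_i\in g\End(Z_i).
\end{equation}
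Put $K=K_0$ and $L=L_0$. From now on $\hT$ is formed at the point $\fp$ supporting $K$.

\begin{lem}\label{localtriangle}
There is an indecomposable summand $P$ of $Z_0$ in $\hT$ and a triangle
\[\tau P\xrightarrow{x}P\xrightarrow{w}K\xrightarrow{\Se v}\Se P,\]
such that $\langle w,\varphi v\rangle\neq0$ precisely for the invertible $\varphi\in\hEnd(P)$. The maps $\tau^iw$ and $\tau^iv$ are the right and left minimal versions of $w_i$ and $v_i$, respectively.
\end{lem}

\begin{proof}
Let $\varphi\in\hEnd(Z_i)$. By Lemma \ref{completion} (ii), $\varphi v_i$ and $w_i\varphi$ are morphisms of $\T$. If $\langle w_i,\varphi v_i\rangle\neq0$, then $v_i=\psi\varphi v_i$ by \eqref{absorb}, so $\varphi$ is not in the radical. Choose a primitive idempotent $e$ with $\langle w_i,ev_i\rangle\neq0$ and let $P_i$ be its image. By \eqref{absorb}, the maps $ev_i:L_i\to P_i$ and $w_ie:P_i\to K_i$ are minimal versions of $v_i$ and $w_i$.

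Removing a trivial summand from the triangle containing $v_i$ leaves a triangle $L_i\to P_i\to P'\to K_{i-1}$. Its middle map is radical, so its last map is the minimal version of $w_{i-1}$. By Lemma \ref{completion} (v), the maps $w_i$ and $w_ic_i=\tau w_{i-1}$ factor through each other in $\hT$. Hence $\tau P'\cong P_i$ over $K_i$, and the statement follows with $P=P_0$.
\end{proof}

Let $\bP$, $\mathbf{K}$ and $\mathbf{L}$ be the sums of the translates of $P$, $K$ and $L$ under the functors $\tau^a[b]$, $0\leq a<m$, $0\leq b<2m$. We identify $\tau\bP$ with $\bP$ and write $x$, $w$, $v$ also for the sums of the translated maps. Then $x$ is a radical endomorphism of $\bP$, and as a morphism it is isomorphic to all of its translates. Let $\cP\subseteq\T$ be the thick subcategory generated by $\mathbf{K}$.

We call $U\in\T$ \emph{flat} if in $\hT$ it is the direct sum of translates of $P$ and of an object $U'$ with $\hHom(\bP,U')=0=\hHom(U',\bP)$. Such a $U'$ is also orthogonal to $\cP$ on both sides.

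\begin{prop}\label{smooth}
\begin{enumerate}[(i)]
\item The element $x$ is not a zero divisor of $\hEnd(\bP)$, and it generates the radical both as a left and as a right ideal.
\item Every object of $\T$ is the direct sum of a flat object and an object of $\cP$.
\end{enumerate}
\end{prop}

\begin{proof}
For $U\in\hT$, the spaces $\bM(U)=\hHom(\bP,U)$ and $\hHom(U,\bP)$ are finitely generated $k[[x]]$-modules, since they are finite dimensional modulo $x$. Let $r(U)$ and $r'(U)$ be their ranks. In both, the torsion submodule is the largest $\mathcal{O}$-submodule of finite length. Let $t(U)$ be the dimension of the torsion of $\bM(U)$. The numbers $r$ and $t$ are the same for all translates of $P$, and $r(P)>0$ by Lemma \ref{completion} (v).

The spaces $\hHom(U,\mathbf{K})$ and $\hHom(\mathbf{L},U)$ are dual, say of dimension $h$. The long exact sequences give
\[\dim w\,\hHom(U,\bP)=\tfrac12(h+r'(U)),\qquad\dim\bM(U)\,v=\tfrac12(h+r(U)).\]
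If $r(U)>0$, these two subspaces are not orthogonal, and by Lemma \ref{localtriangle} a translate of $P$ splits off from $U$. By induction, $U$ has $r(U)/r(P)$ summands that are translates of $P$.

Assume that $t(P)>0$, and choose a non-zero torsion element $\varphi:P'\to P$, where $P'$ is a translate of $P$. By Lemma \ref{completion} (iii) and (iv) it lies in a triangle $P'\to P\to U\to P'[1]$. The image of $\bM(\varphi)$ is non-zero and of finite length. Hence $r(U)=2r(P)$ and $t(U)<2t(P)$. But $U$ contains two translates of $P$ as a summand, a contradiction. So $t(P)=0$, and $x$ is not a zero divisor. For $U=P$ the two subspaces above are now the whole spaces. Thus we get a perfect pairing between $\hHom(P,\bP)$ and $\hHom(\bP,P)$ modulo $x$. It vanishes on radical maps, so these are divisible by $x$. This proves (i).

Let $U\in\T$. If $t(U)>0$, there is a non-zero map from a translate of $P$ to $U$ that is killed by $x$. It factors through a translate of $K$. Since $\bM(K)$ is a simple $\hEnd(\bP)$-module, the resulting morphism of $\T$ is injective on $\bM$, and its cone has smaller $t$. Iterating, we get a triangle $W\to U\to U_1\to W[1]$ with $W\in\cP$ and $t(U_1)=0$, whose last map is zero on $\bM$. After splitting off translates of $P$ from $U_1$, we are left with an object $U'$ with $\bM(U')=0$. Serre duality gives $\hHom(U',\mathbf{K})=0$, and Nakayama's Lemma gives $\hHom(U',\bP)=0$. So $U_1$ is flat. The map $U_1\to W[1]$ vanishes on all summands of $U_1$ in $\hT$, so it is zero by Lemma \ref{completion} (ii).
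\end{proof}

We now restrict attention to the $\tau$-orbit of $P$. Let $P_i=\tau^iP$ and let $e\leq m$ be the $\tau$-period of $P$. Put
\[M(U)=\hHom(P_0\oplus\dots\oplus P_{e-1},U),\qquad\partial_iU=\Hom(L_i,U),\qquad\partial U=\bigoplus_{0\leq i<e}\partial_iU.\]
Then $M(U)$ is a module over $\hEnd(P_0\oplus\dots\oplus P_{e-1})$. By Proposition \ref{smooth} this ring is hereditary, and its indecomposable projective modules $M(P_i)$ are uniserial of infinite length. For flat $U$ the following facts are immediate. The module $M(U)$ is projective. Composition with $\tau^iv$ identifies $\partial_iU$ with $\hHom(P_i,U)$ modulo radical maps. A morphism $f:U\to K_i$ vanishes if and only if $M(f)=0$.

\begin{prop}\label{slope}
There is a flat object $Q$ and, for every $n\geq0$, a morphism $q_n:\tau^nZ_0\to Q$ with $0\neq\image M(q_n)\subseteq\rad^nM(Q)$.
\end{prop}

\begin{proof}
The maps $a_i$ turn the modules $M_i=M(Z_i)$ into a chain $M_0\supset M_1\supset\dots$, in which $M_i/M_{i+1}$ is the top of $M(P_i)$. The indecomposable summand of $Z_{i+1}$ through which $v_{i+1}$ factors is mapped into the radical by $a_i$, and it is not killed by $w_{i+1}$. Hence $M_{i+1}=M_{i+2}+\rad M_i$, and every $M_i/M_j$ with $j>i$ has a simple top. Let $N=\bigcap_jM_j$. By completeness,
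\[M_i\cong M(P_i)\oplus N\qquad\text{and}\qquad M_j/N=\rad^{j-i}(M_i/N).\]

For flat $U$ call $f:U\to Z_i$ \emph{null} if $\image M(f)\subseteq N$, or equivalently if $f$ lifts to all $Z_j$ with $j\geq i$. As $N$ is Noetherian, the sum $N'$ of the images of all null maps is the image of a single null map $u:U_1\to Z_0$. Let $u_i:U_1\to Z_i$ be lifts of $u$. Our aim is to show that $N'=N$.

Let $d_i(U)$ be the codimension of the null maps in $\Hom(U,Z_i)$. Then
\[d_i(U)=\sum_{j\geq i}\dim w_j\Hom(U,Z_j),\]
and this vanishes for large $i$. Every map $\tau Z_l\to Z_{j+1}$ factors through $(a_{j+1},c_{j+1})$, and $w_{j+1}c_{j+1}=\tau w_j$. Therefore $d_{i+1}(\tau Z_l)=d_i(Z_l)$. By Lemma \ref{waist} (ii) the cokernel of $M(c_{l+1})$ has finite length, so composition with $c_{l+1}$ takes non-null maps to non-null maps. Thus $d_{i+1}(Z_{l+1})\leq d_i(Z_l)$. Consequently there is a largest $n\geq0$ such that $d_{l+n}(Z_l)\neq0$ for all $l$, and we have $d_{l+n+1}(Z_l)=0$ for large $l$.

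Let $i$ be large, and let $f:Z_{i-n}\to Z_i$ and $f':Z_i\to Z_{i+n}$ be non-null. We claim that $f'\psi f$ is non-null for some $\psi\in\End(Z_i)$. Since $f$ does not lift to $Z_{i+1}$, we have $w_if\neq0$. By Serre duality and \eqref{absorb} there are $y\in\partial_iZ_{i-n}$ and $\psi$ with $\psi fy=v_i$. Assume that $f'\psi f$ is null. Then its image on $M$ lies in $N'$, so $f'v_i=u_{i+n}y_1$ for some $y_1\in\partial_iU_1$. As $d_i(U_1)=0$ and $w_iv_i\neq0$, the map $v_i$ does not factor through $y_1$. Lemma \ref{waist} (i) gives $y_1=hv_i$ for some $h:Z_i\to U_1$. The non-null map $f'-u_{i+n}h$ kills $v_i$, so it factors through a non-null map $Z_{i-1}\to Z_{i+n}$. This contradiction proves the claim.

The claim implies $2n\leq n$, that is $n=0$. It also shows that all radical endomorphisms of $Z_i$ are null for large $i$: otherwise apply it with $f=f'$ a non-null element of the highest possible power of the radical. In particular $\End(Z_i)$ preserves $N$.

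Now let $\tilde y:P_i\to Z_i$ have image in $N$, and let $y\in\partial_iZ_i$ be its class. Then $w_i\End(Z_i)y=0$, so $v_i$ does not factor through $y$. Hence $y=\varphi v_i$, where $\varphi$ is radical by \eqref{character} and therefore null. Letting $i$ run through $e$ consecutive large values we get $N=N'+\rad N$. Thus $N=N'$.

Let $Q$ be the flat summand of the cone of $u$, and let $q:Z_0\to Q$ be the induced map. Since $M_0/N$ has no non-zero submodule of finite length, the kernel of $M(q)$ is $N$. Define $q_n$ as the composite
\[\tau^nZ_0\to\tau^{n-1}Z_1\to\dots\to Z_n\to\dots\to Z_0\xrightarrow{q}Q\]
of translates of the $c_i$, of the $a_i$, and of $q$. The image of $M(q_n)$ has finite colength in $M_n/N=\rad^n(M_0/N)$, as required.
\end{proof}

\section{Representation type in the cases $\Z[\bA_\infty^\infty]$ and $\Z[\bD_\infty]$}

We keep the notation of Section 4 and show that flat indecomposable modules with $\partial U\neq0$ do not occur in infinite families. The following construction is an analogue of the tubular mutations of Lenzing and Meltzer \cite{LM93}. For flat $U$, complete the evaluation map to a triangle
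\[L_U=\bigoplus_{0\leq i<e}L_i\otimes\partial_iU\longrightarrow U\longrightarrow U^+\longrightarrow L_U[1],\]
and put $\varepsilon U=\tau U^+$. Let $\mathcal{F}$ be the category of flat objects modulo the morphisms that factor through $\cP$. It is a subcategory of the Verdier quotient $\T/\cP$. The morphisms factored out are radical, and by Proposition \ref{smooth} (i) they vanish in $\hT$. So $M$ and $\partial$ are defined on $\mathcal{F}$.

\begin{lem}\label{mutation}
Let $U$ and $V$ be flat.
\begin{enumerate}[(i)]
\item The object $U^+$ is flat and $M(U)=\rad M(U^+)$.
\item A map $U\to V$ whose image on $M$ lies in $\rad^nM(V)$, $n\geq1$, extends to $U^+$, and the image of any extension lies in $\rad^{n-1}M(V)$. A map $V\to U^+$ whose image on $M$ lies in $M(U)$ lifts to $U$.
\item The assignment $\varepsilon$ is a fully faithful endofunctor of $\mathcal{F}$, and $\partial_i\varepsilon\cong\partial_i$.
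\item The images of $\End(U)$ and of $\Hom(U,\varepsilon U)$ in $\prod_{0\leq i<e}\End_k(\partial_iU)$ are orthogonal complements for the trace form.
\end{enumerate}
\end{lem}

\begin{proof}
In $\hT$ the defining triangle is the sum of a trivial triangle and of triangles $L_i\to P_i\to P_{i-1}\to K_{i-1}$, one for each summand $P_i$ of $U$. This gives (i). In (ii), the first map vanishes on $\partial$ and hence on $L_U$, and the statement on the image holds because $x$ is not a zero divisor. The composite of the second map with $U^+\to L_U[1]$ vanishes on $M$, so it is zero.

The maps $U\to U^+$ are invertible in $\T/\cP$. By (ii), conjugation with them identifies the morphisms $U\to V$ of $\mathcal{F}$ with the morphisms $U^+\to V^+$ of $\mathcal{F}$. So $\varepsilon$ is a fully faithful functor. Let $\pi:\varepsilon U\to\Se L_U=\bigoplus K_i\otimes\partial_iU$ be the translate of the last map of the triangle. By Lemma \ref{localtriangle}, $y\mapsto\langle\pi,y\rangle$ is a natural isomorphism $\partial_i\varepsilon U\to\partial_iU$.

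Serre duality identifies the middle term of the exact sequence
\[\Hom(U,\varepsilon U)\to\Hom(U,\Se L_U)\to\Hom(U,\Se U)\]
with $\prod\End_k(\partial_iU)$. The first map becomes $g\mapsto\partial g$, and the second becomes the transpose of $\partial:\End(U)\to\prod\End_k(\partial_iU)$. This proves (iv).
\end{proof}

\begin{prop}\label{nil}
Let $Y$ be flat and let $g:Y\to\varepsilon Y$ be a radical morphism. Then the endomorphism $\partial g$ of $\partial Y$ is nilpotent.
\end{prop}

\begin{proof}
Put $Y_n=\varepsilon^nY$ and let $g_n:Y_n\to Y_{n+1}$ represent $\varepsilon^n(g)$. The maps $g_n$ are radical. The object $Y_n$ arises from $\tau^nY$ by applying $(-)^+$ exactly $n$ times. Let $j_n:\tau^nY\to Y_n$ be the canonical map. In $\T/\cP$ we have $g_nj_n=j_{n+1}\tau^n(\bar g)$, where $\bar g=j_1^{-1}g$. Fix a flat object $U$. In three steps we show that $\varprojlim\Hom(Y_n,U)$ is finite dimensional.\\

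\emph{Step 1: The kernels of $j_n^*:\Hom(Y_n,U)\to\Hom(\tau^nY,U)$ have bounded dimension.}
By Lemma \ref{completion} (iii) there are finitely many maps $s:Y\to\tau^aZ_0$ that generate $\hHom(Y,\tau^aZ_0)$ for $m$ consecutive values of $a$. The composites $\tau^a(q_n)\tau^n(s)$ form a map $\tau^nY\to Q'$, where $Q'$ is flat and independent of $n$.

This map is injective on $M$. Indeed, a non-zero element of $M(\tau^nY)$ survives under a projection $\tau^nY\to P_i$. By Proposition \ref{slope} there are $a$ and $\iota:P_i\to\tau^{n+a}Z_0$ such that $\tau^a(q_n)\iota$ is non-zero, and hence injective on $M$. The composite of the projection with $\iota$ is an $\mathcal{O}$-linear combination of the maps $\tau^n(s)$.

The image of $M(\tau^nY)$ lies in $\rad^nM(Q')$. By Lemma \ref{mutation} (ii) we obtain maps $Y_n\to Q'$ that are injective on $M$. Now the kernel of $j_n^*$ is dual to the cokernel of $\Hom(\Se^{-1}U,j_n)$. A map $\Se^{-1}U\to Y_n$ whose composite with $Y_n\to Q'$ is zero vanishes on $M$, so it lifts along $j_n$. Hence this cokernel has dimension at most $\dim\Hom(\Se^{-1}U,Q')$.\\

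\emph{Step 2: An operator of negative degree.}
Let $J_n$ be the space of morphisms $\tau^nY\to U$ in $\mathcal{F}$ that vanish on $M$. An element of $J_{n+1}$ extends to a map $Y_{n+1}\to U$ that vanishes on $M$. So composition with $\tau^n(\bar g)$ maps $J_{n+1}$ to $J_n$. Since $\tau^m\cong[-2m]$, the sum $\bigoplus_nJ_{mn}$ is a finitely generated graded $R$-module. The $m$-fold composites define an operator $\sigma$ of degree $-1$ on it, which is $R$-linear because $R$ acts centrally on $\T/\cP$.

On the associated sheaf the kernels of the powers of $\sigma$ stabilize. The quotient $\mathcal{N}$ by their union embeds into $\mathcal{N}(-1)$, so its Hilbert polynomial is constant. Thus some power $\sigma^l$ has bounded rank in large degrees.

The morphisms $\tau^{mn}Y\to U$ that factor through $\cP$ form a finitely generated $R$-module. Its support is contained in $\{\fp\}$, and it is in fact empty, as these morphisms vanish in $\hT$. So for large $n$ we may regard $J_{mn}$ as a subspace of $\Hom(\tau^{mn}Y,U)$.\\

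\emph{Step 3: The limit.}
The sequences $(f_n)$ with $f_n=f_{n+1}g_n$ and $f_0=0$ form a subspace $E$ of finite codimension in the limit. The functor $\varepsilon$ preserves the rank of the image of a morphism on $M$. So the rank of $M(Y_n)\to M(Y_{n+l})$ depends only on $l$, and it is constant for large $l$. For such $l$, the image of $M(Y_0)$ in $M(Y_{n+l})$ has finite colength in the image of $M(Y_n)$. Since $M(U)$ is projective, it follows that $M(f_n)=0$ for all $(f_n)\in E$ and all $n$.

Hence $f_{mn}j_{mn}$ lies in $J_{mn}$ and in the image of every power of $\sigma$. By Steps 1 and 2, the images of $E$ in the spaces $\Hom(Y_{mn},U)$ have bounded dimension. So $E$ is finite dimensional.\\

Let $Y_\infty$ be the homotopy colimit of the $g_n$ in the stable category of all $A$-modules. By Serre duality, $\Hom(V,Y_\infty)=\varinjlim\Hom(V,Y_n)$ is finite dimensional for flat $V$. The same holds for $V\in\cP$, since the number of translates of $P$ in $Y_n$ does not depend on $n$. By Proposition \ref{smooth} (ii) it holds for all simple $V$. After removing a projective summand, $Y_\infty$ therefore has a finite dimensional socle and is finite dimensional. Its identity then factors through one of the radical maps $g_n$, so $Y_\infty=0$. Thus $\varinjlim\partial Y_n=0$, which means that $\partial g$ is nilpotent.
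\end{proof}

\begin{thm}\label{tame}
If $A$ has a stable component $\Z[\bA_\infty^\infty]$ or $\Z[\bD_\infty]$, then $A$ is not wild.
\end{thm}

\begin{proof}
Let $Y$ be a sum of $n$ pairwise non-isomorphic flat indecomposable modules of dimension at most $d$, on none of which $\partial$ vanishes. Put $D=\sum_{0\leq i<e}(\dim\partial_iY)^2$, so that $D\geq n^2/e$.

By the Harada-Sai Lemma we have $(\rad\End(Y))^b=0$ for $b=2^d$. So the radical strictly lowers a filtration of $\partial Y$ with at most $b$ steps, and the image of $\End(Y)$ under $\partial$ has dimension at most $n+\frac12(1-\frac1b)D$.

The object $\varepsilon Y$ is again a sum of $n$ pairwise non-isomorphic indecomposables. Hence the radical maps have codimension at most $n$ in $\Hom(Y,\varepsilon Y)$. By Proposition \ref{nil} their image under $\partial$ is a linear space of nilpotent matrices. Such a space is isotropic for the trace form, as one sees by polarizing the second coefficient of the characteristic polynomial. So the image of $\Hom(Y,\varepsilon Y)$ has dimension at most $n+\frac12D$.

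By Lemma \ref{mutation} (iv) the two dimensions add up to $D$. This gives $D\leq4bn$, and hence $n\leq4be$.

The objects $U$ for which $\bM(U)$ has finite length form a thick subcategory $\mathcal{B}\supseteq\cP$ of $\T$. An indecomposable module outside $\mathcal{B}$ is flat, and one of its first $2m$ shifts has $\partial\neq0$. So there are only finitely many such modules in each dimension. If $A$ were wild, Theorem \ref{global} would show that $\mathcal{B}$ contains all simple modules. But $Z_0\notin\mathcal{B}$.
\end{proof}

\section{Representation type of blocks}

It remains to exclude components $\Z[\bA_\infty]$ for tame blocks. Until the end of the proof of Theorem \ref{wild} we assume that $A$ is not wild and has a non-periodic indecomposable non-projective module. All complexities are then at most two, by \cite[Theorem 3.1]{FW10} and \cite[Theorem 2.1]{FW11}. Passing to two general linear forms, we may take $R=k[s,t]$. Let $\mathcal{E}(U,V)$ be the quotient of the sheaf $\mathcal{H}(U,V)$ on $\mathbb{P}^1$ by its torsion, and let $\omega$ be the canonical sheaf of $\mathbb{P}^1$.

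\begin{lem}\label{duality}
The map $\Hom(U,V)\to H^0(\mathcal{E}(U,V))$ is surjective, and there is a natural isomorphism $\mathcal{E}(U,V)\cong\mathcal{E}(V,\tau U)^\vee\otimes\omega$.
\end{lem}

\begin{proof}
Koszul objects on $(s,t)$ vanish. So in the stable category of all modules there is a natural Mayer-Vietoris triangle $V\to V_s\oplus V_t\to V_{st}\to V[1]$, where the subscripts denote localizations (see \cite[Sections 6 and 7]{BIK08}). It yields a natural exact sequence
\[0\to H^1(\mathcal{H}(U,V[-1]))\to\Hom(U,V)\to H^0(\mathcal{H}(U,V))\to0.\]
Torsion sheaves have no $H^1$, so the first statement follows.

Apply the sequence to $\Hom(V[2mn],\Se U)$ and dualize, using Serre duality in $\T$ and on $\mathbb{P}^1$. We obtain surjections $\Hom(U,V[2mn])\to H^0(\mathcal{E}(V,\tau U)^\vee\otimes\omega(n))$. They are compatible with $R$, and their kernels have bounded dimension for $n\geq0$. Passing to sheaves gives the second statement.
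\end{proof}

\begin{thm}[\cite{D90}, see also \cite{BD04}]\label{drozd}
Let $\Lambda$ be a $k[[t]]$-algebra that is free of finite rank. If none of the algebras $\Lambda/t^l\Lambda$ is wild, then $\Lambda$ is nodal. This means that $\Lambda$ is contained in a hereditary order $H$ with $\rad H=\rad\Lambda$, such that $S\otimes_\Lambda H$ has length at most two over $\Lambda$ for every simple right $\Lambda$-module $S$.
\end{thm}

\begin{lem}\label{nodal}
For every $G\in\T$, all completed stalks $\Lambda$ of $\mathcal{E}(G,G)$ are nodal.
\end{lem}

\begin{proof}
We may assume that the point is $t=0$, and we write $t$ also for the local coordinate. Suppose that $\Lambda/t^l\Lambda$ is wild. Extend scalars to $\F$ and use \eqref{quadratic} to choose a module $N$ over this algebra with $\dim N=O(n)$ and $p(N)\geq n^2$. Then $N$ is the cokernel of a map $\Lambda^a\to\Lambda^b$ of the form $(f_0,t^l)$, with $a,b=O(n)$. As $f_0$ matters only modulo $t^l$, this map may be taken to come from a morphism $f:G^a[-2mh]\to G^b$, with $h$ independent of $n$.

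Put $F=\hHom(G,-)$, and choose $c$ such that $t^c$ kills the torsion of $F(G\oplus G[1])$. Let $C$ be the cone of $t^{2c}f$ and let $T$ be the torsion submodule of $F(C)$. Then $T$ contains $\coker F(t^{2c}f)$, and the quotient embeds into the torsion of $F(G^a[1])$. Let $C_0$ be the cone of $t^c$ on the source of $t^{2c}f$. There is a map $C_0\to C$ over $G^a[1]$. The module $F(C_0)$ is killed by $t^{2c}$ and maps onto the torsion of $F(G^a[1])$. Hence
\[t^{2c}T=t^{2c}\coker F(t^{2c}f)\cong N.\]
So $N$ is defined over every field of definition of $C$, and $p(C)\geq n^2$. But $C$ is represented by a module of dimension $O(n)$, and $A$ is not wild. This is a contradiction for large $n$.
\end{proof}

\begin{thm}\label{wild}
If $A$ is not wild, then it has no stable component $\Z[\bA_\infty]$.
\end{thm}

\begin{proof}
Let $Z$ be indecomposable and non-periodic. Its support is infinite, so $\mathcal{E}(Z,Z)\neq0$. Define the rank of $Z$ as the maximal number of non-zero orthogonal idempotents in the generic fibre of $\mathcal{E}(Z,Z)$. As in Lemma \ref{completion} (v), almost split triangles of non-periodic modules split at the generic point. Thus a module of quasi-length $n$ in a component $\Z[\bA_\infty]$ has rank at least $n$. It therefore suffices to show that the rank of $Z$ is at most six.

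Put $G=\bigoplus_{0\leq a<m}\tau^aZ$ and $\mathcal{A}=\mathcal{E}(G,G)$. The locally projective $\mathcal{A}$-module $\mathcal{V}=\mathcal{E}(G,Z)$ has a local endomorphism ring by Lemma \ref{duality}. By the same lemma, $\mathcal{W}=\mathcal{A}^\vee\otimes\omega$ is isomorphic to $\mathcal{E}(G,\tau G)$. Since $G$ and $\tau G$ are locally isomorphic, $\mathcal{W}$ is an invertible bimodule, and
\begin{equation}\label{negative}
\mathcal{W}^{\otimes m}\cong\mathcal{E}(G,\tau^mG)\cong\mathcal{A}(-1).
\end{equation}

By Lemma \ref{nodal}, $\mathcal{A}$ is an order in a semisimple algebra. Replacing each completed stalk $\Lambda$ by $H$ gives a hereditary order $\tilde{\mathcal{A}}\supseteq\mathcal{A}$. By Tsen's theorem it is a product of hereditary orders in matrix algebras over smooth projective curves $C$. For $y\in C$ let $H_y$ be the corresponding block of $H$, let $J_y$ be its radical, and let $e_y$ be the number of its simple modules. Call $y$ \emph{glued} if $H_y\not\subseteq\Lambda$. Recall that the invertible fractional ideals of $H_y$ are the powers of $J_y$, and that on $C$ we have $\tilde{\mathcal{A}}^\vee\otimes\omega=\omega_C\otimes\prod_yJ_y^{1-e_y}$ (cf. \cite[Section 39]{Re75}).

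The invertible bimodule $\Lambda^\vee$ commutes with $\rad\Lambda$, and hence with its left order $H$. So $\Lambda^\vee H$ is an invertible $H$-bimodule. It lies between $H^\vee$ and $(\rad\Lambda)^\vee=(\rad H)^{-1}H^\vee$. Its block at $y$ equals $H_y^\vee$ if and only if $H_y\subseteq\Lambda$, and otherwise it equals $J_y^{-1}H_y^\vee$. Taking degrees in \eqref{negative} now shows, for every curve $C$ with genus $g_C$, that
\[2g_C-2+\#\{\text{glued points of }C\}+\sum_{y\text{ not glued}}\Bigl(1-\frac1{e_y}\Bigr)<0.\]
Hence $C$ is rational, and its order defines a weighted projective line (see \cite{GL87}, \cite{RV01}). If $C$ has no glued point, this order is a direct factor of $\mathcal{A}$ and the weighted projective line is domestic. Its indecomposable vector bundles have rank at most six. So we may assume that $\mathcal{V}$ is supported on the other curves. Each of these has exactly one glued point $y$ and at most one further point $y'$ with $e_{y'}>1$. If there is none, let $y'\neq y$ be arbitrary.

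On such a curve, $\tilde{\mathcal{V}}=\mathcal{V}\otimes_\mathcal{A}\tilde{\mathcal{A}}$ is a sum of line bundles. Two line bundles with the same top at $y$ differ by a shift at $y'$. So they are linearly ordered by the existence of a map that is non-zero on this top. Let $\mathcal{J}\subseteq\mathcal{A}$ be the product of the ideals $J_y$ at the glued points, and let $\tilde V_j$ be the multiplicity spaces of the semisimple module $\tilde{\mathcal{V}}/\tilde{\mathcal{V}}\mathcal{J}$. It follows that the image of $\End(\tilde{\mathcal{V}})$ in $\prod_j\End_k(\tilde V_j)$ is the stabilizer of one flag in each $\tilde V_j$.

The endomorphisms of $\mathcal{V}$ are those of $\tilde{\mathcal{V}}$ that preserve $\mathcal{V}/\mathcal{V}\mathcal{J}$. Let $V_i$ be the multiplicity spaces of the latter module. Then $\tilde V_j=\bigoplus_iV_i^{c_{ij}}$, where $c_{ij}$ is the multiplicity of the $i$-th simple $\Lambda$-module in the $j$-th simple $H$-module. Since $\End(\mathcal{V})$ is local, the system consisting of the $V_i$ and the flags is indecomposable. Nodality says that $\sum_jc_{ij}\sum_{i'}c_{i'j}\leq2$ for all $i$. So this system is either one space with at most two flags, or one space with a flag and a decomposition into two summands. These are subspace problems of Dynkin type $\bA$ and $\bD$, whose indecomposables have dimension one and at most two, respectively. In both cases the rank of $Z$, which is $\sum_j\dim\tilde V_j$, is at most two.
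\end{proof}

\begin{proof}[Proof of the Main Theorem]
All $A$-modules have finite complexity, so Theorem \ref{webb} applies to $\Theta$. If $A$ is wild, then Proposition \ref{euclid} and Theorem \ref{tame} leave only $\Theta\cong\Z[\bA_\infty]$. The converse is Theorem \ref{wild}. The periodic stable components of a connected representation-infinite selfinjective algebra are tubes by \cite{HPR80}.
\end{proof}

By the theorem of Friedlander and Suslin \cite{FS97}, finite dimensional cocommutative Hopf algebras satisfy (fg). We obtain:

\begin{cor}
Let $B$ be a block of a finite group scheme over $k$. If $B$ is wild, then all components of its stable Auslander-Reiten quiver have tree class $\bA_\infty$. If $B$ is tame, then none of them is isomorphic to $\Z[\bA_\infty]$.
\end{cor}

In the same way the Main Theorem applies to the pointed Hopf algebras of \cite{MPSW10}, and to the Frobenius-Lusztig kernels and their Borel parts in all cases where (fg) is known \cite{Dru11}. It does not decide the representation type when all modules are periodic, and in that case the tree class cannot do so: the preprojective algebras of type $\bA_5$ and $\bA_6$ both have only tubes as stable components, but the first is tame and the second is wild.

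\end{document}
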